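\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\ee}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\PP}[1]{\boldsymbol{\Pi}^0_{#1}}
\newcommand{\SG}[1]{\boldsymbol{\Sigma}^0_{#1}}

\begin{document}

\title{Flat fixed points, smooth conjugacies and the Borel complexity of interval diffeomorphisms.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that smooth conjugacy of increasing $C^\infty$ diffeomorphisms of the interval is a Borel relation, and we find its exact place in the Borel hierarchy: it is $\PP7$-complete. Nothing is assumed about the fixed points. Smooth conjugacy is also Borel on the real line, and on the circle away from Liouville rotation numbers. The proofs rest on a dichotomy. Between consecutive flat fixed points, either there are only countably many candidates for a smooth conjugacy, or conjugacies of increasing finite differentiability can be corrected so that they converge to a smooth one.
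\end{abstract}

\section{Introduction}
\label{sect:intro}

The classical theory of smooth conjugacy on an interval has two ingredients: a \textbf{local model} at each fixed point, and a \textbf{continuation} of the local conjugacies along orbits. The local models are due to Sternberg \cite{Sternberg} for hyperbolic fixed points and to Takens \cite{Takens} for those with finite order of tangency to the identity. No such models are available at \emph{flat} fixed points, where the tangency has infinite order. There the map need not even embed in a smooth flow \cite{Sergeraert}.

The general problem is surveyed by O'Farrell and Roginskaya \cite{OR}. For an isolated flat endpoint they reduce it to deciding whether some member of a one-parameter family of $C^1$ conjugacies is $C^\infty$. This leaves uncountably many candidates to be examined. When there are infinitely many fixed points one must also match the two fixed point sets and make compatible choices on all the complementary intervals.

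Descriptive set theory gives a precise form to the question of whether such an uncountable search can be avoided: is the set of conjugate pairs a Borel set? This is a basic test of a classification problem \cite{Foreman}, and in dynamics it often fails. It fails for isomorphism of ergodic transformations \cite{FRW} and for topological conjugacy of diffeomorphisms in high dimensions \cite{FG}. By a theorem of Hjorth \cite{Hjorth} it already fails for conjugacy of increasing homeomorphisms of the interval. For differentiable conjugacy in one dimension, Kunde \cite{Kunde} showed that smooth conjugacy of circle diffeomorphisms has no complete numerical invariant, and asked whether it is Borel. Hevessy and Vejnar \cite{HV} showed that conjugacy in the $C^1$ diffeomorphism group of the interval cannot be classified by countable structures. Neither result decides whether the relation is Borel, and we know of no earlier answer for $C^\infty$ conjugacy on the interval or the line.

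In this paper we give the answer in both cases, see Table~\ref{table:1}. On the interval the result is optimal: seven alternating countable quantifiers are enough to express smooth conjugacy, and fewer are not. Sets which arise naturally in analysis seldom have such a high finite rank (compare \cite{Sofronidis}). On the circle we reduce Kunde's question to the case of Liouville rotation numbers, which we do not treat.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline
Orientation-preserving maps & Conjugacy & Complexity\\
\hline\hline
homeomorphisms of $[0,1]$ & topological & not Borel \cite{Hjorth}\\
$C^\infty$ diffeomorphisms of $[0,1]$ & $C^\infty$ & $\PP7$-complete\\
$C^\infty$ diffeomorphisms of $\R$ & $C^\infty$ & Borel\\
$C^\infty$ diffeomorphisms of $S^1$, not Liouville & $C^\infty$ & Borel\\
\hline
\end{tabular}
\caption{The complexity of conjugacy. The last three rows are proved below.}
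\label{table:1}
\end{table}

By compactness it is a Borel condition that two diffeomorphisms of the interval be $C^r$-conjugate for every finite $r$. The difficulty is that the conjugacy may depend on $r$, and we will see that this condition does not imply smooth conjugacy. Our analysis has four parts:
\begin{itemize}
\item a \textbf{decomposition} of the interval into blocks bounded by flat fixed points, which all $C^2$ conjugacies match up in the same way;
\item a \textbf{dichotomy} on each block, according to whether bounded sets of symmetries are finite or infinite;
\item an \textbf{approximation} in the second case, in which powers of a small symmetry are used to improve the differentiability of a conjugacy; and
\item a \textbf{gluing} of the conjugacies on the different blocks.
\end{itemize}

Definitions and classical results are collected in \S\ref{sect:basics}, and the theorems are stated in \S\ref{sect:results}. In \S\ref{sect:criterion} we prove a criterion for smooth conjugacy, and in \S\ref{sect:upper} we count its quantifiers. The examples which show that the count is sharp are constructed in \S\ref{sect:lower}. The line and the circle are treated in \S\ref{sect:line}, and \S\ref{sect:conc} describes what is left open. Two derivative calculations are given in the appendices.

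\section{Finitely versus infinitely differentiable conjugacies}
\label{sect:basics}

Throughout, diffeomorphisms preserve orientation, \emph{smooth} means $C^\infty$, and composition of diffeomorphisms is written as a product. We put $I=[0,1]$.

\begin{definition}
Let $f$ and $g$ be smooth diffeomorphisms of intervals. A \emph{conjugacy} from $f$ to $g$ is a diffeomorphism $h$ with $hf=gh$, and a \emph{symmetry} of $f$ is a conjugacy from $f$ to itself. An \emph{arc} of $f$ is a component of $\{x: f(x)\ne x\}$. The \emph{order} of a fixed point is the order of vanishing of $f-\id$ there, and the point is \emph{flat} if its order is infinite. A \emph{block} of a diffeomorphism of $I$ is a component of the complement of the flat points in $(0,1)$.
\end{definition}

Fixed points inside a block are isolated, although they may accumulate at its ends and their orders may be unbounded.

For a function $v$ on a compact interval let $\|v\|_r$ be the largest of the essential suprema of $|v|,|Dv|,\dots,|D^rv|$. For $r\ge1$ this is taken to be infinite unless $D^{r-1}v$ exists and is Lipschitz. For a diffeomorphism put
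\[
N_r(h)=\max\{\|h\|_r,\ \sup 1/Dh\},\qquad r\ge3 .
\]
The value of $N_r$ on a product or an inverse is bounded in terms of its values on the factors. The diffeomorphisms between two given compact intervals with $N_r\le C$ form a compact set in the $C^{r-1}$ topology. We also use the Hadamard--Kolmogorov inequality
\begin{equation}\label{eq:interp}
\|v\|_i\le C\|v\|_0^{1-i/r}\|v\|_r^{i/r},\qquad 0\le i\le r,
\end{equation}
where $C$ depends only on $r$ and the interval.

\begin{theorem}[Kopell \cite{Kopell}]\label{thm:kopell}
Let $v$ be a $C^2$ diffeomorphism of a half-open interval with no interior fixed point. A $C^1$ diffeomorphism which commutes with $v$ and fixes an interior point is the identity.
\end{theorem}

Thus the $C^1$ symmetries of $f$ on an arc, with at least one endpoint included, act freely on the arc. By H\"older's theorem on free actions (see \cite{Navas}) there is an injective homomorphism $\tau$ from this group to $\R$, the \emph{translation number}, such that $\tau(f)=1$ and, at every point $x$ of the arc,
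\begin{equation}\label{eq:sign}
\operatorname{sign}\big[(u(x)-v(x))(f(x)-x)\big]=\operatorname{sign}\,[\tau(u)-\tau(v)].
\end{equation}
A symmetry preserving each arc is \emph{uniform} on a set if it has the same translation number on all arcs meeting that set. The next lemma collects well known consequences of Kopell's theorem, with proofs for completeness.

\begin{lemma}\label{le:basic}
Let $f$ be a smooth diffeomorphism of an interval $J$, and let $u$ be a $C^r$ symmetry, $r\ge2$, with a fixed point in $J$.
\begin{enumerate}
\item[(i)] $u$ maps each arc to itself.
\item[(ii)] $u$ has the $r$-jet of the identity at every flat point in the closure of the union of the arcs.
\item[(iii)] $u$ has the same translation number on both sides of an interior fixed point of $f$ of order $d\le r$.
\item[(iv)] If $J$ is compact and $|\tau(u)|\le n\in\N$ on an arc, then $|\log Du|\le nV$ on that arc, where $V=\sup|\log Df|+\operatorname{var}(\log Df)$.
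\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose $u$ moves an endpoint $p\in J$ of an arc. The component of $\{u\ne\id\}$ containing $p$ is $f$-invariant and has an endpoint in $J$. Theorem~\ref{thm:kopell} with $v=u$ makes $f$ the identity near $p$, a contradiction.

(ii) If the point is an endpoint of an arc, then on that arc $u$ lies between $f^{-n}$ and $f^n$ for some $n$, and both are infinitely tangent to the identity there. Otherwise it is an accumulation point of endpoints of arcs, which are fixed by $u$.

(iii) Call the point $p$. If the numbers differ, then some $w=u^nf^{-m}$ has non-zero translation numbers of opposite signs on the two sides. For large $l$, near $p$ the map $w$ lies between $f^{\pm l}$ and $f$ lies between $w^{\pm l}$. The first fact gives $w(x)=x+c(x-p)^d+o(|x-p|^d)$, and the second gives $c\ne0$. So $(w-\id)(f-\id)$ has the same sign on both sides of $p$, contrary to \eqref{eq:sign}.

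(iv) Let $a=\lim_{l\to\infty}f^l(x)$. We have $Du(x)=Du(f^l(x))\,Df^l(x)/Df^l(u(x))$. The forward images of the interval between $x$ and $u(x)$ overlap at most $n$ times, so the logarithm of the quotient $Df^l(x)/Df^l(u(x))$ is at most $n\operatorname{var}(\log Df)$ in modulus. Now let $l\to\infty$ and note that $Du(a)$ lies between $Df(a)^{\pm n}$.
\end{proof}

Now let $f$ and $g$ be smooth diffeomorphisms of $I$ satisfying
\begin{equation}\tag{A}
\text{for every $r\ge2$ there is a $C^r$ conjugacy $k_r$ from $f$ to $g$.}
\end{equation}
By Lemma~\ref{le:basic}(i) all $C^2$ conjugacies agree on the endpoints of arcs. Taking $r$ large shows that they, and their inverses, preserve the finite orders of fixed points. Hence they all map a given block $B$ of $f$ onto the same block $B'$ of $g$.

Let $J\subset B$ be a compact interval. A conjugacy $k$ on $I$ is \emph{adapted} to $J$ if it is $C^d$, where $d\ge2$ is at least the order of every fixed point in $J$. If $k$ and $k'$ are both adapted, then $k^{-1}k'$ is uniform on $J$ by Lemma~\ref{le:basic}(iii).

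\begin{definition}
A $C^2$ conjugacy $h:\overline B\to\overline{B'}$ is \emph{coherent} if, for every compact interval $J\subset B$, the symmetry $k^{-1}h$ is uniform on $J$ for one (equivalently every) $k$ adapted to $J$.

The block $B$ is \emph{rigid} if there is an $r$ such that, for every $C$, only finitely many uniform symmetries of $f|_{\overline B}$ satisfy $N_r\le C$. Otherwise it is \emph{flexible}.
\end{definition}

By Lemma~\ref{le:basic}(iii), smooth conjugacies on $\overline B$ are coherent and smooth symmetries are uniform. If $h$ is coherent, then the coherent conjugacies are precisely the maps $hu$ with $u$ a uniform $C^2$ symmetry. In particular a coherent conjugacy, like a uniform symmetry, is determined by its value at any one point of $B$ not fixed by $f$.

\section{Classification theorems}
\label{sect:results}

The first theorem says what has to be added to (A).

\begin{theorem}[Conjugacy criterion]\label{thm:criterion}
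Smooth diffeomorphisms $f$ and $g$ of $I$ are smoothly conjugate if and only if {\rm(A)} holds and for every $r\ge3$ there is a constant $C_r$ such that
\begin{enumerate}
\item every flexible block has a coherent conjugacy with $N_r\le C_r$, and
\item every rigid block has a smooth conjugacy with $N_r\le C_r$.
\end{enumerate}
\end{theorem}

On a flexible block only finite differentiability is required. On a rigid block the coherent conjugacies with $N_r<\infty$ form a countable set when $r$ is large, so there are only countably many maps to test. Both alternatives are needed even when there is a single arc.

\begin{theorem}[No interior fixed points]\label{thm:single}
Suppose that $f$ has no fixed point in $(0,1)$ and has uncountably many $C^r$ symmetries for every finite $r$. Then {\rm(A)} implies that $f$ and $g$ are smoothly conjugate. Without the hypothesis on symmetries this is false: there are smooth diffeomorphisms of $I$ with no interior fixed points which are $C^r$-conjugate for every finite $r$ but are not smoothly conjugate.
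\end{theorem}

Groups of smooth diffeomorphisms are given the Polish topology of uniform convergence of all derivatives on compact sets. Recall that the $\SG1$ sets are the open sets, the $\PP n$ sets are the complements of $\SG n$ sets, and the $\SG{n+1}$ sets are the countable unions of $\PP n$ sets. A $\PP n$ set is \emph{complete} if every $\PP n$ subset of the Cantor set is a continuous preimage of it. It is then not $\SG n$. Our reference for these notions is \cite{Kechris}.

\begin{theorem}[The interval]\label{thm:main}
The set of smoothly conjugate pairs of smooth diffeomorphisms of $I$ is $\PP7$-complete. In particular it is Borel.
\end{theorem}

\begin{theorem}[The line and the circle]\label{thm:line}
Smooth conjugacy is a Borel relation on the smooth diffeomorphisms of $\R$, and on the smooth diffeomorphisms of the circle whose rotation number is rational or Diophantine.
\end{theorem}

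\section{The conjugacy criterion}
\label{sect:criterion}

The conditions of Theorem~\ref{thm:criterion} are necessary, as one sees by restricting a smooth conjugacy to the blocks. Here we prove that they are sufficient. In the first two steps $B$ is a flexible block, and $Z_r$ and $H_r$ denote the uniform symmetries and the coherent conjugacies on $\overline B$ with $N_r<\infty$.

\subsection{Step 1: approximation of symmetries}

We combine bounds on iterates with interpolation, a technique familiar from the work of Herman \cite{Herman} and Yoccoz \cite{Yoccoz} on circle maps.

\begin{lemma}\label{le:approx}
If $3\le r<R$, then every $u\in Z_{r+1}$ is a $C^r$ limit of elements of $Z_R$.
\end{lemma}

\begin{proof}
We may assume that $u\ne\id$. Since the groups $Z_R$ decrease, we may also assume that $\delta=(r+1)/R$ satisfies $r^2\delta<1$. As $B$ is flexible there is an infinite set of uniform symmetries on which $N_R$ is bounded. These maps are uniformly bi-Lipschitz, so they move a given point of an arc within a compact subset of that arc. Their translation numbers are therefore bounded, as well as distinct. By taking quotients of two of them we obtain $s\in Z_R$ with $N_R(s)$ bounded and $\tau(s)$ non-zero, arbitrarily small, and of the same sign as $\tau(u)$. Constants below are independent of $s$.

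Put $m=\lfloor\tau(u)/\tau(s)\rfloor$, which is arbitrarily large. By Lemma~\ref{le:basic}(iv),
\begin{equation}\label{eq:first}
|\log Ds^j|\le C,\qquad 0\le j\le m .
\end{equation}
For each $x$ the points $x,s(x),\dots,s^m(x)$ are in monotone order, and by \eqref{eq:first} consecutive ones are at least $e^{-C}|s(x)-x|$ apart. Hence $\|s-\id\|_0\le C/m$. Since $u$ and $s$ are uniform, $u(x)$ lies between $s^m(x)$ and $s^{m+1}(x)$ for every $x\in\overline B$, so
\begin{equation}\label{eq:zero}
\|u-s^m\|_0\le C/m .
\end{equation}
By \eqref{eq:interp} we have $\|s-\id\|_{r+1}\le Cm^{\delta-1}$, and therefore
\begin{equation}\label{eq:small}
\|\log Ds\|_r\le Cm^{\delta-1}.
\end{equation}
It follows from \eqref{eq:first} and \eqref{eq:small} that $\|s^m\|_{r+1}\le Cm^{r\delta}$ (see Appendix~\ref{app:iter}). Interpolation between this bound and \eqref{eq:zero} gives
\[
\|u-s^m\|_r\le Cm^{(r^2\delta-1)/(r+1)},
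\]
which tends to zero as $m\to\infty$.
\end{proof}

\subsection{Step 2: smooth conjugacies on a flexible block}

\begin{proposition}\label{pr:flex}
If $H_R\neq\emptyset$ for every $R$, then every $h\in H_{r+1}$, $r\ge3$, is a $C^r$ limit of smooth conjugacies.
\end{proposition}

\begin{proof}
Let $i>r$, $h_i\in H_i$ and $h'\in H_{i+1}$. Applying Lemma~\ref{le:approx} to $h'^{-1}h_i$ and composing with $h'$ shows that $h_i$ is a $C^{i-1}$ limit of elements of $H_{i+1}$. Given $\eta>0$ we can thus start from $h_{r+1}=h$ and choose $h_{i+1}\in H_{i+1}$ with $\|h_{i+1}-h_i\|_{i-1}\le2^{-i}\eta$. As in the usual Mittag-Leffler argument, the limit is smooth and is within $\eta$ of $h$ in $C^r$. It satisfies the conjugacy equation, and it is a diffeomorphism if $\eta$ is small.
\end{proof}

This proves the first part of Theorem~\ref{thm:single}. Indeed, with a single arc every $C^2$ conjugacy is coherent, and if the block were rigid then the $C^r$ symmetries would be countable for some $r$.

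\subsection{Step 3: gluing}

Assume the conditions of Theorem~\ref{thm:criterion}. Let $K$ be the set of flat points in the closure of the union of the arcs, and call the components of $(0,1)\setminus K$ \emph{pieces}. The flat points of a piece form an open and closed subset of it, so each piece is either a block or an interval on which $f=\id$. By Lemma~\ref{le:basic}(ii), $k_r$ and $k_s$ have the same $s$-jet at $p\in K$ when $s\le r$. They therefore define an infinite jet $j_p$.

For each $r\ge3$ and each piece $P$ there is a smooth conjugacy $h_{P,r}:\overline P\to k_r(\overline P)$ which has the jet $j_p$ at each endpoint $p\in K$, and such that $\sup_P\|h_{P,r}\|_r<\infty$. For blocks the bound is given by the hypothesis and Proposition~\ref{pr:flex}, and the jets are correct by Lemma~\ref{le:basic}(ii). If $f=\id$ on $P$, then any diffeomorphism onto $k_r(\overline P)$ is a conjugacy. In this case use Borel's lemma to find a smooth function $\psi$ with the required endpoint values and jets. Then $k_r-\psi$ is a $C^r$ limit of smooth functions which vanish at both endpoints and near those in $K$. So $h_{P,r}$ can be taken as close to $k_r$ in $C^r$ as we wish.

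If there is only one piece we are done. Otherwise every piece has an endpoint in $K$, and Taylor's theorem gives constants $C_r'$ such that, on $\overline P$,
\[
\|h_{P,r}-k_s\|_{s-1}\le C_r'|P|,\qquad 2\le s\le r .
\]
List the pieces as $P_1,P_2,\dots$. If the list is infinite choose $r(n)\to\infty$ so slowly that $C'_{r(n)}|P_n|\to0$; if it is finite take $r(n)=3$. Define $h=h_{P_n,r(n)}$ on $\overline{P_n}$ and $h=k_2$ elsewhere. For each $s\ge2$ the difference $h-k_s$ is a sum of $C^s$ functions, the $n$th of which is supported in $\overline{P_n}$. Their $C^{s-1}$ norms tend to zero and the pieces are disjoint, so the sum converges in $C^{s-1}$. Thus $h$ is smooth. Its derivative is positive on each $\overline{P_n}$ and equals $Dk_2$ elsewhere, and $hf=gh$. This proves Theorem~\ref{thm:criterion}.

\section{The upper bound}
\label{sect:upper}

We use repeatedly the fact that projection along a compact factor preserves closed sets, and hence $\SG2$ sets. For example, the existence of a conjugacy on $I$ with $N_r\le C$ is a closed condition on $(f,g)$. So the set $\cA$ of pairs satisfying (A) is $\PP3$.

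For rational $x\in(0,1)$ and $c\in\N$, let $\cA_{x,c}$ be the $\PP3$ set of pairs in $\cA$ such that $f(x)\ne x$ and some conjugacy on $I$ has $N_3\le c$. In the first two steps $B$ is the block containing $x$, and Borel classes are relative to $\cA_{x,c}$.

\subsection{Step 1: finite systems of conditions}

Consider an unknown coherent conjugacy $h$ and an unknown uniform symmetry $u$ on $\overline B$. A \emph{system} is a finite list of conditions of the form
\[
N_r(w)\le C\qquad\text{or}\qquad w(x)\in U,
\]
where $w$ is $h$, $u$ or $hu$, $C\in\N$, and $U$ is a closed interval with rational endpoints. We require the list to include a bound on some $N_r$ for each unknown which occurs. An unknown which does not occur is omitted in what follows.

\begin{lemma}\label{le:system}
The solvability of a system is a $\PP2$ condition on $(f,g)$. It is a closed condition if $h$ does not occur.
\end{lemma}

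\begin{proof}
By Lemma~\ref{le:basic}(ii) with $r=2$ we can extend $u$ to $I$ by the identity, and $h$ by a conjugacy with $N_3\le c$. So we may look for $(h,u)$ in a fixed compact set $\mathcal K$ of pairs of diffeomorphisms of $I$ with bounded $N_3$.

Let $J$ range over the compact intervals in $(0,1)$ which have rational endpoints and contain $x$ in their interior. The condition that $J$ contains no fixed point of order greater than $d$ is open in $f$, and hence so is $J\subset B$. A bound $N_r(w)\le C$ holds on $\overline B$ if and only if it holds on every $J\subset B$. By \eqref{eq:sign} a symmetry $w$ is uniform on $J$ if and only if
\[
\sigma(y)\sigma(y')\ge0\quad\text{for all }y,y'\in J,\qquad\text{where }\sigma=(w^n-f^m)\cdot(f-\id),
\]
for all $n\ge1$ and $m\in\Z$. This is a closed condition on $(f,w)$. Consequently there is a closed set $\mathcal F$ of quadruples $(f,g,h,u)$, with $(h,u)\in\mathcal K$, which expresses every requirement on a solution except the coherence of $h$. The second assertion follows.

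Fix $(f,g)$ and $J\subset B$, and let $k$ be adapted to $J$. The pairs $(h,u)$ in the section of $\mathcal F$ for which $k^{-1}h$ is uniform on $J$ form a compact set. This set is independent of $k$ and decreases as $J$ increases. So the system has no solution if and only if there exist $J$, $d\ge2$, $C'$ and $k$ with $N_{d+1}(k)\le C'$ such that
\begin{itemize}
\item $kf=gk$,
\item $J$ contains no fixed point of order greater than $d$, and
\item there is no $(f,g,h,u)\in\mathcal F$ for which $k^{-1}h$ is uniform on $J$.
\end{itemize}
The first condition is closed in $(f,g,k)$ and the other two are open. Since $k$ ranges over a compact set and $(J,d,C')$ over a countable set, unsolvability is $\SG2$.
\end{proof}

\subsection{Step 2: conditions on one block}

A \emph{label} is a triple $\ell=(r,C,U)$. It \emph{names} $h$ if $h$ is the only coherent conjugacy with $N_r(h)\le C$ and $h(x)\in U$. Labels name uniform symmetries in the same way. On a rigid block every smooth conjugacy and every smooth symmetry has a name, because it belongs to a finite set $\{N_r\le C\}$ whose members take distinct values at $x$.

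A label names a smooth map if and only if two things hold. First, there are no two disjoint rational subintervals of $U$ which both contain the value at $x$ of a solution. Second, for every $r'$ there is a $C'$ such that some solution also has $N_{r'}\le C'$. The block is flexible if and only if for every $r$ there is a $C$ such that, for every $n$, there are $n$ disjoint intervals $U$ for which the system $N_r(u)\le C$, $u(x)\in U$ is solvable. Lemma~\ref{le:system} therefore gives the following classes:
\[
\begin{array}{ll}
\text{$\ell$ names a smooth symmetry} & \PP3,\\
\text{$\ell$ names a smooth conjugacy} & \PP4,\\
\text{$B$ is flexible} & \PP5.
\end{array}
\]
Symmetries are one level cheaper than conjugacies. To exploit this we separate the existence of a smooth conjugacy from the bounds on it, using the following two conditions.
\begin{description}
\item[$(\mathrm E)$] Either $B$ is flexible or some label names a smooth conjugacy.
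\item[$(\mathrm N_{r,C})$] There is a coherent conjugacy with $N_r\le C$. Moreover, either $B$ is flexible, or for every label naming a smooth conjugacy $h$ there is a label naming a smooth symmetry $u$ such that $N_r(hu)\le C$.
\end{description}
Condition $(\mathrm E)$ is the union of a $\PP5$ and a $\SG5$ condition, so it is $\PP6$. The last clause of $(\mathrm N_{r,C})$ says that for every $\ell$ one of two $\SG4$ statements holds. The first is that $\ell$ does not name a smooth conjugacy. The second is that some $\ell'$ names a smooth symmetry and the system consisting of $\ell$, $\ell'$ and $N_r(hu)\le C$ is solvable. Hence $(\mathrm N_{r,C})$ is $\PP5$.

\subsection{Step 3: all blocks together}

We claim that $f$ and $g$ are smoothly conjugate if and only if
\begin{equation}\label{eq:formula}
(f,g)\in\cA,\qquad \forall B\ (\mathrm E),\qquad\text{and}\qquad\forall r\ \exists C\ \forall B\ (\mathrm N_{r,C}).
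\end{equation}
These conditions imply those of Theorem~\ref{thm:criterion}, since on a rigid block $hu$ is smooth. Conversely, if $h_0$ is a smooth conjugacy on $I$, then they hold with $C\ge N_r(h_0)$ and $u=h^{-1}h_0$.

Every block contains a rational point which is not fixed. So $\forall B$ means `for all $x$ and $c$, if $(f,g)\in\cA_{x,c}$ then \dots', and this operation preserves the classes $\PP5$ and $\PP6$. Thus \eqref{eq:formula} is a $\PP7$ condition.

\section{The lower bound}
\label{sect:lower}

The examples use a mechanism discovered by Sergeraert \cite{Sergeraert}: a perturbation which is tiny where a flow is fast can have huge derivatives where the flow is slow. We apply it by conjugation, as Eynard-Bontemps does in her work on centralizers \cite{Eynard,EB}. Each slow region imposes one arithmetic condition on a conjugacy, and we choose the derivative at which this condition is felt.

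\subsection{Step 1: a family of maps}

Let $B_i=(2^{-i},2^{1-i})$ for $i\ge1$. In $B_i$ choose disjoint compact intervals $L_\nu$, indexed by $\nu=(i,k)$ with $k\ge0$, which accumulate only at the right endpoint. Use the same pattern, up to scale, for every $i$. Write $\lambda L$ for the interval concentric with $L$ and $\lambda$ times as long, and put $S_\nu=\frac15L_\nu$. Take smooth functions $\rho_\nu$ and $\chi_\nu$ with values in $[0,1]$ such that
\[
\rho_\nu=1\text{ on }S_\nu,\quad\operatorname{supp}\rho_\nu\subset\tfrac25L_\nu,\qquad
\chi_\nu=1\text{ on }\tfrac35L_\nu,\quad\operatorname{supp}\chi_\nu\subset\tfrac45L_\nu .
\]
Let $X_0\ge0$ be a smooth function on $I$ whose zeros are $0$, the endpoints of the $B_i$ and the points of the $S_\nu$. We take it to vanish to infinite order at all of them and to satisfy $X_0\le|L_\nu|/200$ on $L_\nu$. For sufficiently small $\ee_\nu>0$ the vector field
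\[
X=X_0+\sum_\nu\ee_\nu\rho_\nu
\]
is smooth, and it is positive on each $B_i$. Let $\phi^t$ be its flow, and let $\theta:B_i\to\R$ be a coordinate in which $\phi^t(\theta)=\theta+t$.

Let $p_1<p_2<\cdots$ be the primes and put $Q_k=p_1\cdots p_k$, with $Q_0=1$. To each odd $k$ assign a \emph{type} $n\in\{1,\dots,k\}$, so that every $n\ge1$ occurs infinitely often. Put $q_\nu=Q_k$ if $k$ is even and $q_\nu=Q_k/p_n$ if $k$ has type $n$.

Given integers $e_\nu\ge2$ and real numbers $\beta_\nu$, define on $B_i$
\[
W(\theta)=\theta+\sum_k\ee_\nu^{e_\nu}\chi_\nu\sin2\pi q_\nu\theta,\qquad
\widetilde W(\theta)=\theta+\sum_k\ee_\nu^{e_\nu}\chi_\nu\sin2\pi(q_\nu\theta-\beta_\nu),
\]
and
\[
f=W\phi^1W^{-1},\qquad g=\widetilde W\phi^1\widetilde W^{-1},\qquad h_t=\widetilde W\phi^tW^{-1}.
\]
Let $f$ and $g$ fix the remaining points of $I$, and write $d_\nu(t)=|\sin\pi(q_\nu t-\beta_\nu)|$. The following estimates are proved in Appendix~\ref{app:model}.

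\begin{lemma}\label{le:model}
If each $\ee_\nu$ is small enough, independently of the exponents $e_\nu$ and phases $\beta_\nu$, then $W$ and $\widetilde W$ are diffeomorphisms of $B_i$ and the following hold.
\begin{enumerate}
\item[(a)] For $|t|\le1$ the function $h_t-\phi^t$ on $B_i$ is supported in the interiors of the $L_\nu$, and on $L_\nu$
\[
\|h_t-\phi^t\|_r\le\ee_\nu+d_\nu(t)\,\ee_\nu^{e_\nu-r-1},\qquad r\le i+k .
\]
The same is true of $f-\phi^1$ and $g-\phi^1$, without the second term.
\item[(b)] If $t\in\R$ and $h_t(\frac13S_\nu)\subset S_\nu$, then $\sup_{S_\nu}|D^rh_t|\ge d_\nu(t)\,\ee_\nu^{e_\nu+1-r}$ for every $r\ge2$.
\end{enumerate}
\end{lemma}

Fix such numbers $\ee_\nu$, also satisfying $\ee_\nu\le2^{-i-k}|S_\nu|/(p_{k+1}p_{k+2})$. By (a), $f$ and $g$ are smooth diffeomorphisms of $I$ whose arcs are the $B_i$. They depend continuously on the sequence $(e_\nu)$ in the product topology. For fixed $i$ and $t$ the hypothesis of (b) holds for all large $k$, because the $\theta$-length $|S_\nu|/\ee_\nu$ of $S_\nu$ tends to infinity.

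Every $C^1$ conjugacy $h$ from $f$ to $g$ on $\overline{B_i}$ is one of the $h_t$. Indeed $W$ and $\widetilde W$ are the identity near the left endpoint, so Theorem~\ref{thm:kopell} applies to the symmetry $\widetilde W^{-1}hW$ of $\phi^1$ and shows that it equals some $\phi^t$.

\subsection{Step 2: the times of smooth conjugacies}

\begin{lemma}\label{le:rational}
Fix $i$ and suppose that, for even $k\ge2$, $\beta_\nu=0$ and $e_\nu$ is independent of $k$. If $h_t$ is smooth on $\overline{B_i}$, then $t$ is rational with square-free denominator.
\end{lemma}

\begin{proof}
Let $\delta_k$ be the distance from $Q_kt$ to $\Z$. Lemma~\ref{le:model}(b) with $r=e_\nu+2$ gives $\delta_k=O(\ee_\nu)$ for even $k$. For large even $k$ we therefore have $p_{k+1}p_{k+2}\delta_k<\frac12$, and so $\delta_{k+2}=p_{k+1}p_{k+2}\delta_k\ge\delta_k$. Since these numbers tend to zero, they vanish.
\end{proof}

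We can now finish the proof of Theorem~\ref{thm:single}. Work on $\overline{B_1}$, which may be rescaled to $I$. Take $e_\nu=2$ and $\beta_\nu=0$ for even $k$, and take $e_\nu=n+1$ and $\beta_\nu=q_\nu/p_n$ for $k$ of type $n$.

Given $r$, let $t$ be the fractional part of $1/p_1+\dots+1/p_r$. For $k\ge r$ we have $d_\nu(t)=0$ unless $k$ has type $n>r$, and in that case $e_\nu\ge r+2$. The bound in Lemma~\ref{le:model}(a) is thus at most $2\ee_\nu$, and $h_t$ is a $C^r$ conjugacy on $\overline{B_1}$.

Suppose that some $h_t$ is smooth. By Lemma~\ref{le:rational}, $t$ has a square-free denominator. Choose a prime $p_n$ which does not divide it. For large $k$ of type $n$ we have $q_\nu t\in\Z$, so $d_\nu(t)\ge\sin(\pi/p_n)$. Then $D^{n+3}h_t$ is unbounded by Lemma~\ref{le:model}(b), a contradiction.

\subsection{Step 3: a normal form for $\PP7$ sets}

The next lemma is the topological form of a quantifier identity from recursion theory \cite{KSW}.

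\begin{lemma}\label{le:normal}
For every $\PP7$ subset $A$ of the Cantor set there are $\SG4$ sets $A_{j,m}$, $j,m\ge1$, such that $\omega\in A$ if and only if, for every $j$, $\omega\in A_{j,m}$ for all but finitely many $m$.
\end{lemma}

\begin{proof}
Every $\SG{n+1}$ set is a countable disjoint union of $\PP n$ sets, where $\PP0$ means clopen. This is clear for $n=0$. In general, replace the terms $P_b$ of a union of $\PP n$ sets by $P_b\setminus\bigcup_{a<b}P_a$, and apply the inductive hypothesis to the complement of $\bigcup_{a<b}P_a$.

Write a $\PP6$ set as a decreasing intersection of $\SG5$ sets, and split each of these into disjoint $\PP4$ sets. A point belongs to the intersection if and only if it belongs to infinitely many of the resulting $\PP4$ sets. Take complements, and apply this to each of the $\SG6$ sets whose intersection is $A$.
\end{proof}

\subsection{Step 4: the reduction}

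Let $A$ be a $\PP7$ subset of the Cantor set. Enumerate the pairs $(j,m)$ by $i\ge1$. Given $\omega$, call $i$ \emph{good} if $\omega\in A_{j,m}$ and \emph{bad} otherwise. The set of sequences in $\N^\N$ which tend to infinity is $\PP3$-complete \cite[\S23.A]{Kechris}, and $A_{j,m}$ is an increasing union of $\PP3$ sets. So there are sequences $z_{i,n}\in\N^\N$, depending continuously on $\omega$, such that $z_{i,n}$ tends to infinity for all large $n$ if $i$ is good, and for no $n$ if $i$ is bad. We choose the data as follows:
\[
\begin{array}{l|cc}
 & e_\nu & \beta_\nu\\ \hline
k=0 & j+1 & 1/2\\
k\ge2\text{ even} & i+1 & 0\\
\text{$k$ the $l$th integer of type $n$} & i+1+z_{i,n}(l) & 0
\end{array}
\]
The pair $(f,g)$ depends continuously on $\omega$. To complete the proof of Theorem~\ref{thm:main} we show that it is smoothly conjugate if and only if $\omega\in A$, that is, if and only if each $j$ has only finitely many bad indices.

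Suppose $h$ is a smooth conjugacy. It is an increasing bijection of the common fixed point set, so it fixes every $2^{-i}$ and is infinitely tangent to the identity at $0$. On $B_i$ it equals some $h_t$, and $t$ has a square-free denominator by Lemma~\ref{le:rational}. If $p_n$ divides this denominator, then $d_\nu(t)\ge\sin(\pi/p_n)$ for all large $k$ of type $n$. Lemma~\ref{le:model}(b) then forces $z_{i,n}\to\infty$. So if $i$ is bad, then $t\in\Z$ and $d_{(i,0)}(t)=1$.

For large $i$ the map $h$ sends $\frac13S_{(i,0)}$ into $S_{(i,0)}$, because $h-\id=o(2^{-i})$ on $B_i$. If such an $i$ is bad, then Lemma~\ref{le:model}(b) gives $\sup_{B_i}|D^{j+2}h|\ge1$. Since $D^{j+2}h(0)=0$, this happens only finitely often for each $j$.

Conversely, suppose $\omega\in A$. If $i$ is bad put $t_i=0$. If $i$ is good choose a large $n$ with $z_{i,n}\to\infty$, and choose $t_i\in[0,1]\cap p_n^{-1}\Z$ so close to $\frac12$ that $d_{(i,0)}(t_i)\le\ee_{(i,0)}^{\,i+2}$. Let $h=h_{t_i}$ on $B_i$ and $h=\id$ elsewhere. For each fixed $r$ the bound in Lemma~\ref{le:model}(a) applies and is at most $2\ee_\nu$ for all but finitely many $\nu$:
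\begin{itemize}
\item for $k=0$ and $i\ge r$ this holds unless $i$ is one of the finitely many bad indices with $j\le r$;
\item for $k\ge1$ and $i>r$ it holds because $e_\nu\ge r+2$;
\item for each $i\le r$ and all large $k$, either $d_\nu(t_i)=0$, or $i$ is good, $k$ has the chosen type $n$, and $e_\nu\ge r+2$.
\end{itemize}
The map equal to $\phi^{t_i}$ on each $B_i$ is smooth on $I$, since $X$ vanishes to infinite order outside the $B_i$. It differs from $h$ by a sum of smooth functions with disjoint supports whose $C^r$ norms tend to zero for every $r$. So $h$ is smooth. Its derivative is positive on the $B_i$ and equals $1$ elsewhere, and $hf=gh$, as required.

\section{The line and the circle}
\label{sect:line}

Theorem~\ref{thm:line} is deduced from the interval case with the help of two classical embedding results.

\begin{theorem}[\cite{Sternberg,Takens} and \cite{Szekeres,Sergeraert}]\label{thm:flows}
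Near a fixed point of finite order, a smooth diffeomorphism is the time-one map of a smooth vector field. A smooth diffeomorphism of a half-open interval with no interior fixed point is the time-one map of a $C^1$ vector field, its \emph{Szekeres field}, which is smooth in the interior.
\end{theorem}

Suppose $J$ is a compact invariant interval in which all fixed points have finite order. By Theorem~\ref{thm:kopell}, a uniform symmetry with translation number $t$ agrees near each fixed point with the time-$t$ map of the local field. It is therefore smooth on $J$. Such a symmetry exists precisely when, on every arc, the flows continued from the two ends have the same time-$t$ map. So the translation numbers of the smooth symmetries form a closed group $G(J)$ with $\Z\subset G(J)\subset\R$.

We twice replace maps by models, using the following remark. Suppose that every map has a model, that the relation of being a model is analytic, and that two maps are conjugate if and only if their models are. If conjugacy of models is Borel, then conjugacy of the original maps and its complement are both analytic. They are then Borel by Souslin's theorem.

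\subsection{Step 1: the ends of the line}

The identity and the maps of $\R$ without fixed points make up three conjugacy classes, each a Borel set. For any other $f$ the set $\Sigma(f)$ of endpoints of arcs is non-empty, and can be enumerated by Borel functions of $f$.

Near an end of $\R$ at which $\Sigma(f)$ does not accumulate, $f$ either is the identity or has no fixed point. We add an endpoint there, with the chart $e^{-|\theta|}$. In the first case $\theta=x$. In the second case $\theta$ is the time coordinate of the Szekeres field of the unbounded arc, taken with its finite endpoint. The map $f$ extends smoothly. In the second case every smooth conjugacy is a translation in the coordinates $\theta$, by Theorem~\ref{thm:kopell}, and in the first case it can be modified to be one near the end. So two maps are conjugate if and only if their completions are.

Being a completion is an analytic relation, since it asserts the existence of certain charts and vector fields. By the remark it is enough to treat diffeomorphisms of a fixed interval $M$ for which $\Sigma(f)$ accumulates at each endpoint missing from $M$. From now on $\Sigma(f)$ also includes the endpoints which belong to $M$.

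\subsection{Step 2: exhaustion by compact intervals}

Let $\sigma:\Sigma(f)\to\Sigma(g)$ be an increasing bijection, coded by means of the enumerations. For $a<b$ in $\Sigma(f)$ let $H(a,b)$ be the set of smooth conjugacies $[a,b]\to[\sigma(a),\sigma(b)]$ which agree with $\sigma$. By Lemma~\ref{le:basic}(i) this set is non-empty if and only if there is a smooth conjugacy between these intervals, and also a conjugacy with $N_3<\infty$ which agrees with $\sigma$. By Theorem~\ref{thm:main} the triples $(f,g,\sigma)$ for which every $H(a,b)$ is non-empty form a Borel set $\mathcal B$.

We claim that for such a triple $\sigma$ extends to a smooth conjugacy on $M$. Fix $[a,b]$. The elements of $H(a,b)$ which extend to elements of $H(a',b')$ form a coset of the group of smooth symmetries on $[a,b]$ which extend to $[a',b']$. It suffices to show that this group is constant once $[a',b']$ is large. For then the cosets also become constant, and along an exhaustion of $M$ each of these stable cosets restricts onto the previous one.

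Extensions to the left and to the right are independent, so consider a missing right endpoint. If there is a flat point to the right of $b$, then there is one, $p$, in the closure of the union of the arcs. By Lemma~\ref{le:basic}(ii) any symmetry which extends beyond $p$ can be cut at $p$ and continued by the identity. If there is no such flat point, fix $c>b$ in $\Sigma(f)$. The closed groups $G([c,b'])$ contain $\Z$ and decrease with $b'$, so they are constant for $b'\ge b_0$, say. A symmetry which extends to $b_0$ then extends to every $b'$. This proves the claim.

The conjugacy relation is therefore the projection of $\mathcal B$. By Lemma~\ref{le:basic}(i), $\sigma$ is determined by its value at one point, so $\mathcal B$ has countable sections. The projection of a Borel set with countable sections is Borel by the Lusin--Novikov theorem \cite[18.10]{Kechris}. This proves Theorem~\ref{thm:line} for the line.

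\subsection{Step 3: the circle}

A smooth circle diffeomorphism with Diophantine rotation number is smoothly conjugate to the rotation \cite{Herman,Yoccoz}. So it remains to consider each rational rotation number $p/q$. Let $F$ be the lift with this rotation number, let $T$ be the unit translation, and choose integers with $mp+nq=1$. The group generated by $F$ and $T$ is also generated by $F^qT^{-p}$, which has fixed points, and $F^mT^n$, which has none. The first of these induces a map with fixed points on the circle $\R/\langle F^mT^n\rangle$. Two maps are conjugate if and only if these induced maps are. By the remark we may assume that $f$ and $g$ have fixed points, and we may also assume that neither is the identity.

Let $F$ and $F'$ be the lifts of $f$ and $g$ with fixed points. We claim that $f$ and $g$ are smoothly conjugate if and only if there are $a\in\Sigma(F)$ and $a'\in\Sigma(F')$ such that
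\begin{itemize}
\item for every $r$ there is a $C^r$ conjugacy $k_r$ from $F$ to $F'$ which commutes with $T$ and sends $a$ to $a'$, and
\item there is a smooth conjugacy $h:[a,a+3]\to[a',a'+3]$ from $F$ to $F'$.
\end{itemize}
This condition is Borel by Theorem~\ref{thm:main}, and it is clearly necessary. Suppose that it holds. If $F$ has no flat point, then $h^{-1}k_r$ is uniform for large $r$ and hence smooth, so $k_r$ is smooth. Otherwise there is a flat point $b\in(a,a+1]$ in the closure of the union of the arcs. By Lemma~\ref{le:basic}(ii), $h$ has the same $r$-jets as $k_r$ at $b$ and $b+1$, for every $r$. So $h|_{[b,b+1]}$ induces a smooth conjugacy of the circle. This completes the proof of Theorem~\ref{thm:line}.

\section{Conclusion}
\label{sect:conc}

Although flat fixed points have no normal forms, smooth conjugacy on the interval and the line can be described by countably many conditions on the two maps. In this sense it is simpler than topological conjugacy. Kopell's theorem removes the freedom to match the fixed points in many ways, and the dichotomy controls the freedom which remains on each block. Either there are so few symmetries that the candidates can be listed, or there are enough to correct a conjugacy one derivative at a time. The examples of \S\ref{sect:lower} show that on the interval no description of lower Borel rank exists.

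We have not determined the exact Borel class on the line. Nor does the method cover circle maps with Liouville rotation number. It relies on the bound \eqref{eq:first}, and on the circle the derivatives of the symmetries need not be uniformly bounded.

\appendix

\section{Calculations for the iterates of a small symmetry}
\label{app:iter}

We deduce from \eqref{eq:first} and \eqref{eq:small} that
\begin{equation}\label{eq:iter}
|D^{i+1}s^j|\le Cm^{i\delta},\qquad0\le i\le r,\quad0\le j\le m .
\end{equation}
For $i=0$ this is \eqref{eq:first}. Suppose that it holds for all indices less than $i\ge1$, and differentiate the identity
\[
\log Ds^j=\sum_{l<j}(\log Ds)\circ s^l
\]
$i$ times. By Fa\`a di Bruno's formula each summand gives a bounded number of terms
\[
\big((D^a\log Ds)\circ s^l\big)\,D^{i_1}s^l\cdots D^{i_a}s^l,\qquad a\ge1,\quad i_1,\dots,i_a\ge1,\quad i_1+\dots+i_a=i .
\]
Each is at most $Cm^{\delta-1}m^{(i-a)\delta}\le Cm^{i\delta-1}$ in modulus. Summing over $l$ gives $|D^i\log Ds^j|\le Cm^{i\delta}$, and the corresponding bounds hold for lower derivatives. Finally $D^{i+1}s^j=D^i\exp(\log Ds^j)$ is $Ds^j$ times a sum of products of derivatives of $\log Ds^j$ of total order $i$. This gives \eqref{eq:iter}.

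\section{Calculations for the lower bound}
\label{app:model}

Here we prove Lemma~\ref{le:model}. Fix $\nu$, drop it from the notation, and put $a=\ee^e$ and $d=d(t)$. We consider derivatives up to order $r$, and $K$ denotes constants which depend only on $\nu$ and $r$. If $\ee\le|L|/200$, then the flow takes time at least $10$ to cross each gap between the intervals $\frac15L,\frac25L,\frac35L,\frac45L,L$.

Since $d/d\theta=X\,d/dx$, the $\theta$-derivatives of $x$ and of $\chi$ are bounded by $K$ on $L$. Those of $W-\id$ and $\widetilde W-\id$ are bounded by $Ka$. So for small $\ee$ the maps $W$ and $\widetilde W$ are diffeomorphisms which move $\theta$ by less than $1$, and the derivatives of their inverses are bounded by $K$.

Let $|t|\le1$ and $\vartheta=W^{-1}(\theta)$. On $L$ we have $h_t(\theta)=\theta+t+\Delta(\theta)$, where
\begin{equation}\label{eq:Delta}
\Delta=a\,\chi(\vartheta+t)\sin2\pi(q\vartheta+qt-\beta)-a\,\chi(\vartheta)\sin2\pi q\vartheta .
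\end{equation}
At $\theta$-distance more than $2$ from the supports of the cut-off functions $h_t$ agrees with $\phi^t$. The $\theta$-derivatives of $\Delta$ are bounded by $Ka$. On $\frac25L$ both values of $\chi$ in \eqref{eq:Delta} equal $1$, so
\begin{equation}\label{eq:cos}
\Delta=\pm2ad\cos\big(2\pi q\vartheta+\pi(qt-\beta)\big),
\end{equation}
and there the bound improves to $Kad$. The same bounds hold for
\[
x(\theta+t+\Delta)-x(\theta+t)=\Delta\int_0^1x'(\theta+t+\lambda\Delta)\,d\lambda ,
\]
which is $h_t-\phi^t$ as a function of $\theta$.

On $\frac25L$ we have $X\ge\ee(X_0+\rho)\ge\ee/K$, so $|d^j\theta/dx^j|\le K\ee^{-j}$. On the rest of $L$ we have $X=X_0\ge1/K$, so these derivatives are bounded by $K$. The chain rule now gives
\[
\|h_t-\phi^t\|_r\le Ka\,(1+d\,\ee^{-r})\quad\text{on }L.
\]
Part (a) follows once $\ee\le1/K$ for all $r\le i+k$. For $f$ and $g$ the calculation is the same, with $t=1$ and equal phases in the two terms of \eqref{eq:Delta}, so that $\Delta=0$ on $\frac25L$.

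For (b), suppose that $\theta$ and $h_t(\theta)$ both lie in $S$. Then $\vartheta$ and $\vartheta+t$ lie within $\theta$-distance $1$ of $S$, so \eqref{eq:cos} holds whatever the size of $t$. Near $S$ the map $W$ commutes with the unit translation. Thus on $\frac13S$, which has $\theta$-length greater than $1$, $\Delta$ agrees with a $1$-periodic function of oscillation $4ad$. Every derivative of a periodic function has a zero, so each has supremum at least $4ad$ in modulus. Since $X=\ee$ on $S$ we have $h_t(x)=x+\ee(t+\Delta)$ on $\frac13S$. Hence $D^rh_t=\ee^{1-r}d^r\Delta/d\theta^r$ for $r\ge2$, which proves (b).

\end{document}
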